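\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Spa}{\mathcal{S}}
\newcommand{\FF}{\mathscr{F}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SF}{\mathrm{II}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
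\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{\textbf{A short proof of existence and regularity for\\ prescribed Lorentzian mean curvature graphs}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Byeon, Ikoma, Malchiodi and Mari found conditions on a measure $\rho$ under which the minimizer of the Born--Infeld action solves
\[
-\diver\bigg(\frac{Du}{\sqrt{1-|Du|^2}}\bigg)=\rho
\]
and satisfies logarithmically improved energy and second order estimates. We give a short proof of their results, in a stronger form. The equation is obtained directly from minimality, by varying the minimizer through Lipschitz envelopes. It holds whenever $\rho$ does not charge the union of the light segments. This is the case for every integrable $\rho$ and, in bounded planar domains, for every finite measure. The estimates follow from the divergence theorem applied to one vector field, and gain a full power of the energy density in place of the logarithms.
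\end{abstract}

\tableofcontents

\section{Introduction}

The graph of a function $u:\Omega\subset\R^m\to\R$ with $|Du|<1$ is a spacelike hypersurface of Minkowski space. Prescribing its mean curvature leads to the equation
\begin{equation}\label{BI}\tag{$\mathcal{BI}$}
-\diver(w\,Du)=\rho \quad\text{in }\Omega, \qquad w\doteq\frac{1}{\sqrt{1-|Du|^2}} .
\end{equation}
The same equation governs the potential of a charge $\rho$ in the electrostatics of Born and Infeld \cite{BornInfeld}, and $w$ is called the \emph{energy density}. The natural candidate for a solution is the minimizer $u_\rho$ of
\[
I_\rho(v)\doteq\int_\Omega\Big(1-\sqrt{1-|Dv|^2}\Big)\di x-\int_\Omega v\di\rho
\]
under the constraint $|Dv|\le1$. Since $u_\rho+t\eta$ may violate the constraint for all $t\ne0$, the usual derivation of the Euler--Lagrange equation breaks down. In fact the equation can fail \cite[Corollary 1.10]{BIMM}.

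Our purpose is to give a simple proof of the main existence and regularity results of Byeon, Ikoma, Malchiodi and Mari \cite{BIMM}. These are their Theorem 1.11 for planar domains and its higher dimensional counterparts, Theorems 1.14, 1.19 and 1.20. No result of \cite{BIMM} is used in the proofs.

\medskip
\noindent\textbf{Notation and agreements.}
We write $\cM(\Omega)$ for the finite signed Borel measures with the total variation norm, and set $2^*=2m/(m-2)$, $2_*=2m/(m+2)$. The condition $\rho\in L^q(\Omega')$ means that the restriction of $\rho$ to $\Omega'$ has a density in $L^q$. Balls are open.

Let $|Du|\le1$ on $\Omega$, and set $w=+\infty$ where $|Du|=1$. A \emph{light segment} of $u$ is a closed segment $\overline{xy}\subset\Omega$ with $x\neq y$ and $|u(x)-u(y)|=|x-y|$. We call $u$ \emph{spacelike} if it has none, and \emph{strictly spacelike} if $u\in C^1(\Omega)$ and $|Du|<1$. We say that $u$ \emph{weakly solves} \eqref{BI} on an open set $\Omega'\subset\Omega$ if $w\in L^1_{\rm loc}(\Omega')$ and
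\[
\int w\,Du\cdot D\eta\di x=\int\eta\di\rho\qquad\forall\,\eta\in\Lip_c(\Omega').
\]
As in \cite{BIMM}, there are two settings.
\begin{itemize}
\item[(B)] $\Omega\subset\R^m$ is a bounded domain, $m\ge2$, $\rho\in\cM(\Omega)$ and $\phi\in\Spa(\partial\Omega)$. The admissible class $\cY_\phi(\Omega)$ consists of the $v\in W^{1,\infty}(\Omega)$ with $|Dv|\le1$ that tend to $\phi$ along every segment of $\Omega$ ending on $\partial\Omega$. Here $\Spa(\partial\Omega)\subset C(\partial\Omega)$ is the set of those $\phi$ for which $\cY_\phi(\Omega)$ contains a spacelike function.
\item[(E)] $\Omega=\R^m$, $m\ge3$, and $\rho\in\cM(\R^m)+L^p(\R^m)$ with $p\in(1,2_*]$. The admissible class is $\cY_0(\R^m)\doteq\{v\in L^{2^*}(\R^m): Dv\in L^2,\ |Dv|\le1\}$. By cut-off and mollification, it coincides with the one used in \cite{BIMM}.
\end{itemize}
In both, the direct method and strict convexity give a unique minimizer $u_\rho$. We denote by $w_\rho$ its energy density, by $L_\rho$ the union of its light segments, and by $K_\rho$ the closure of $L_\rho$. The second fundamental form of the graph of $u$ has squared norm
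\begin{equation}\label{SF}
\|\SF\|^2=w^2|D^2u|^2+2w^4|D^2u(Du,\cdot)|^2+w^6\big[D^2u(Du,Du)\big]^2,
\end{equation}
and we write $\SF_\rho$ when $u=u_\rho$. A bound for $\int_U\|\SF_\rho\|^2\di x$ always includes the assertion that $u_\rho\in W^{2,2}(U)$.

\subsection{Known results}

Bounded sources were treated by Bartnik and Simon \cite[Theorem 4.1, Corollaries 4.2 and 4.3]{BS}. Their theorem is the only result about \eqref{BI} that we take for granted.

\begin{theorem}[\cite{BS}]\label{teo_BS}
In setting {\rm(B)}, if $\rho\in L^\infty(\Omega)$, then $u_\rho$ is strictly spacelike, belongs to $W^{2,2}_{\rm loc}(\Omega)$ and weakly solves \eqref{BI}.
\end{theorem}

\begin{remark}\label{rem_reg}
In this situation $u_\rho$ is a strong solution of a linear elliptic equation $a_{ij}\partial_{ij}u=-\rho$ with continuous coefficients. By interior regularity \cite[Lemma 9.16 and Theorem 9.19]{GT}, $u_\rho\in C^{1,\alpha}_{\rm loc}$ for each $\alpha\in(0,1)$, and $u_\rho$ is smooth if $\rho$ is.
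\end{remark}

Point charges in bounded domains were studied by Klyachin and Miklyukov \cite{KM}. In $\R^m$, solvability was proved by Bonheure, d'Avenia and Pomponio \cite{BDP} for radial or locally bounded sources, and by Haarala \cite{Haarala} and Bonheure and Iacopetti \cite{BI} for sources in $L^q$, $q>m$.

The results of \cite{BIMM} concern sources that are locally in $L^2$ away from a compact set $\Sigma$ with $\mathscr{H}^1(\Sigma)=0$. There $\rho$ is mollified, and the problem becomes that of showing uniform integrability of the approximating energy densities. The proof combines a second fundamental form estimate, a growth estimate on balls, a trace inequality, a removable singularity theorem, and an induction on powers of $\log w$ over nested Lorentzian balls. Maniscalco and Mari \cite{MM} adapted this strategy to three-dimensional spacetimes, and Maniscalco \cite{Man} used it for capillary boundary conditions.

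De Filippis and Mingione \cite{DM} recently found the sharp integrability of $\rho$ that excludes light segments. They also showed that, in the plane, $w\in L^1_{\rm loc}$ is enough to exclude them \cite[Theorem 1.11]{DM}. Their solvability results \cite[Theorems 1.3, 1.5 and 1.7]{DM} require $\rho\in L^2_{\rm loc}$. When $\rho$ is globally square integrable, $L^2$ bounds for $w$ are proved in \cite[Theorem 1.7]{DM} on $\R^m$, and in \cite{Man} for the capillary problem on a ball, together with an $L^2$ bound for $\SF$.

\subsection{Our contributions for bounded domains}

We begin with dimension two.

\begin{theorem}\label{teo_2d}
Let $\Omega\subset\R^2$ be a bounded domain, $\phi\in\Spa(\partial\Omega)$ and $\rho\in\cM(\Omega)$.
\begin{itemize}
\item[{\rm(i)}] The minimizer $u_\rho$ has no light segments and weakly solves \eqref{BI} on $\Omega$.
\item[{\rm(ii)}] Let $\FF\subset\Spa(\partial\Omega)$ be compact for uniform convergence, and let $\cI,\eps>0$. There is $\cC=\cC(\Omega,\FF,\cI,\eps)$ such that, if $\phi\in\FF$, $\|\rho\|_{\cM(\Omega)}\le\cI$, and $\rho\in L^2(\Omega')$ for an open set $\Omega'\subset\Omega$, then
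\[
\int_{\Omega'_\eps}\big(\|\SF_\rho\|^2+w_\rho^2\big)\di x\le\cC\int_{\Omega'}(1+\rho^2)\di x,
\]
where $\Omega'_\eps\doteq\{x\in\Omega':\dist(x,\partial\Omega')>\eps\}$.
\item[{\rm(iii)}] If $\rho\in L^\infty_{\rm loc}(\Omega')$ for an open set $\Omega'\subset\Omega$, then on $\Omega'$ the minimizer is strictly spacelike and of class $C^{1,\alpha}_{\rm loc}$ for each $\alpha\in(0,1)$. It is smooth on $\Omega'$ if $\rho$ is.
\end{itemize}
\end{theorem}

\begin{remark}\label{rem_log}
This contains \cite[Theorem 1.11]{BIMM}, and no condition on the singular part of $\rho$ is needed. As for (ii), the integrand estimated in \cite{BIMM} is, for $q_0\ge0$,
\begin{align*}
&(1+\log w)^{q_0}\Big\{w|D^2u|^2+w^3|D^2u(Du,\cdot)|^2+w^5[D^2u(Du,Du)]^2\Big\}\\
&\qquad+w(1+\log w)^{q_0+1}.
\end{align*}
Since $(1+\log w)^{q_0+1}\le c(q_0)w$, it is at most $c(q_0)(\|\SF\|^2+w^2)$. The same comment applies to Theorems \ref{teo_md} and \ref{teo_entire}.
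\end{remark}

Beyond the elementary bound $w_\rho\in L^1_{\rm loc}$, the proof uses three facts, each proved independently of the other two.
\begin{itemize}
\item[$(\PP1)$] Theorem \ref{teo_EL} (\textbf{first variation}): if $|\rho|(L_\rho)=0$, then $u_\rho$ solves \eqref{BI}. We compare $u_\rho$ with the largest $1$-Lipschitz function below $u_\rho+t\eta$, and show that the set where the constraint intervenes contributes only $o(t)$ to the change in area. This needs neither an approximation of $\rho$ nor higher integrability of $w_\rho$.
\item[$(\PP2)$] Lemma \ref{lem_2d} (\textbf{no light segments for $m=2$}): an $L^1$ bound for $w$ on a disc of radius $r$ keeps the oscillation of $u$ on its boundary away from $2r$. This is an application of Jensen's inequality.
\item[$(\PP3)$] Theorem \ref{teo_est} (\textbf{second fundamental form estimate}): in any dimension, such an oscillation bound and $\rho\in L^2$ control $\SF_\rho$ and $w_\rho$ in $L^2$ on a smaller ball. This takes one integration by parts.
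\end{itemize}
The main new ingredient is $(\PP1)$. In higher dimension $(\PP2)$ is not available, and we obtain the following.

\begin{theorem}\label{teo_md}
Let $m\ge3$, in either setting {\rm(B)} or {\rm(E)}. Suppose that $\rho\in L^2_{\rm loc}(\Omega\setminus\Sigma)$ for some compact set $\Sigma\subset\Omega$.
\begin{itemize}
\item[{\rm(i)}] The minimizer $u_\rho$ weakly solves \eqref{BI} on $\Omega\setminus(\Sigma\cap K_\rho)$. In particular, it does so on $\Omega\setminus K_\rho$, and on all of $\Omega$ if $\Sigma\cap K_\rho=\emptyset$.
\item[{\rm(ii)}] For each open set $\Omega'\Subset\Omega\setminus(\Sigma\cup K_\rho)$ we have $\int_{\Omega'}(\|\SF_\rho\|^2+w_\rho^2)\di x<\infty$.
\item[{\rm(iii)}] Item {\rm(iii)} of Theorem \ref{teo_2d} holds for open sets $\Omega'\subset\Omega\setminus K_\rho$.
\end{itemize}
\end{theorem}

In setting (B) this contains \cite[Theorem 1.14]{BIMM}, without the conditions $\mathscr{H}^1(\Sigma)=0$ and $K_\rho\cap\partial\Omega=\emptyset$.

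\subsection{Our contributions for \texorpdfstring{$\Omega=\R^m$}{the entire space}}

In setting (E), Theorem \ref{teo_md} contains \cite[Theorem 1.20]{BIMM}. The next result contains \cite[Theorem 1.19]{BIMM}, where solvability was proved under the further assumption $\rho\in L^2_{\rm loc}(\R^m)$.

\begin{theorem}\label{teo_entire}
Let $m\ge3$, $p\in(1,2_*]$ and $\rho\in L^1(\R^m)+L^p(\R^m)$. Then $u_\rho$ weakly solves \eqref{BI} on $\R^m$. Moreover, given $\cI>0$, there are $\cI_0,\cC>0$, depending only on $m,p,\cI$, such that
\[
\int_{\Omega''}\big(\|\SF_\rho\|^2+w_\rho^2\big)\di x\le\cC\int_{\Omega'}(1+\rho^2)\di x
\]
whenever $\|\rho\|_{L^1+L^p}\le\cI$, the sets $\Omega''\Subset\Omega'\Subset\R^m$ are open, $\dist(\Omega'',\partial\Omega')\ge\cI_0$ and $\rho\in L^2(\Omega')$.
\end{theorem}

\subsection{Outline of the paper}

Section \ref{sec_geo} records a few pointwise identities, and Section \ref{sec_basic} proves the $L^1$ bound for $w_\rho$. Properties $(\PP1)$--$(\PP3)$ are established in Section \ref{sec_tools} and combined in Section \ref{sec_proofs}. We do not revisit the counterexamples of \cite{BIMM}, nor its description of light segments and singularities for point charges.

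\section{Preliminaries from Lorentzian Geometry}\label{sec_geo}

All computations will be done with Euclidean derivatives and Lebesgue measure. For a smooth function $u$ with $|Du|<1$, set
\[
V\doteq w\,Du,\qquad G\doteq I+V\otimes V,\qquad S_{ij}\doteq\partial_jV_i,\qquad H\doteq\tr S=\diver V .
\]
Thus $G$ is the inverse of the metric of the graph, $S$ is the shape operator and $H$ is the mean curvature. Using $w^2=1+|V|^2$ and differentiating, we find
\begin{equation}\label{basic}
G\,Du=wV,\qquad G^{1/2}Du=V,\qquad Dw=S^TDu,\qquad S=w\,G\,D^2u .
\end{equation}
Hence $S=G^{1/2}AG^{-1/2}$ for the symmetric matrix
\begin{equation}\label{defA}
A\doteq w\,G^{1/2}\,D^2u\,G^{1/2}.
\end{equation}
We have $\tr A=H$, and $|A|^2=\tr(S^2)$ equals the expression $\|\SF\|^2$ in \eqref{SF}. The Jacobi equation takes the form
\begin{equation}\label{jacobi}
\diver(SV-HV)=\sum_{i,j}\partial_i\big(V_j\,\partial_jV_i-V_i\,\partial_jV_j\big)=|A|^2-H^2 .
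\end{equation}
Finally, let $\mathring A\doteq A-\frac Hm I$, so that $|A|^2=|\mathring A|^2+H^2/m$. Each eigenvalue $\mu$ of $\mathring A$ is minus the sum of the others, so $\mu^2\le(m-1)(|\mathring A|^2-\mu^2)$. Since $|Du|\le1$, it follows that
\begin{equation}\label{kato}
|\mathring A\,Du|^2\le\frac{m-1}{m}\,|\mathring A|^2 .
\end{equation}

\section{Basic properties of \texorpdfstring{$u_\rho$}{the minimizer}}\label{sec_basic}

Write $a(z)\doteq\sqrt{1-|z|^2}$ for $|z|\le1$. The minimality of $u=u_\rho$ means that
\begin{equation}\label{min}
\int_\Omega\big(a(Dv)-a(Du)\big)\di x\le\int_\Omega(u-v)\di\rho\qquad\text{for every admissible }v .
\end{equation}
If $B\Subset\Omega$ is a ball, a $1$-Lipschitz function on $\overline B$ that equals $u$ on $\partial B$ becomes admissible once it is extended by $u$. Therefore $u$ is also the unique minimizer on $B$ for its own boundary values.

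The next bounds are known. The convexity argument comes from \cite{BDP}, and was adapted to bounded domains in \cite[Section 3]{BIMM}, where the truncation used below also appears.

\begin{proposition}\label{prop_L1}\leavevmode
\begin{itemize}
\item[{\rm(i)}] In setting {\rm(B)}, let $\FF\subset\Spa(\partial\Omega)$ and $E\subset\Omega$ be compact. If $\phi\in\FF$ and $\|\rho\|_{\cM(\Omega)}\le\cI$, then $\int_Ew_\rho\di x\le\cC(\Omega,\FF,\cI,E)$.
\item[{\rm(ii)}] In setting {\rm(E)}, if $\|\rho\|_{\cM+L^p}\le\cI$, then $\|u_\rho\|_\infty+\int_{\R^m}(w_\rho-1)\di x\le\cJ$ for a constant $\cJ=\cJ(m,p,\cI)>0$.
\end{itemize}
In both settings, $w_\rho\in L^1_{\rm loc}(\Omega)$ and $L_\rho$ is a Borel set of Lebesgue measure zero.
\end{proposition}

\begin{proof}
Let $u=u_\rho$, let $\psi$ be admissible and set $u_t=u+t(\psi-u)$ for $t\in(0,1]$. By concavity, the quotient $(a(Du_t)-a(Du))/t$ increases, as $t\downarrow0$, from the integrable function $a(D\psi)-a(Du)\geq-1$ to a limit $\Phi$. By \eqref{min} and monotone convergence,
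\begin{equation}\label{Phi1}
\int_\Omega\Phi\di x\le\int_\Omega(u-\psi)\di\rho .
\end{equation}
Moreover,
\begin{equation}\label{Phi2}
\Phi+1\ge(1-|D\psi|)\,w\qquad\text{where }|D\psi|<1 .
\end{equation}
Indeed, if $|Du|<1$ then $\Phi=w(1-Du\cdot D\psi)-w^{-1}$. If $|Du|=1$, then $a(Du_t)^2\ge t(1-|D\psi|)$ and $\Phi=+\infty$.

(i) Comparison at a nearest boundary point gives $|u-\psi|\le2\dist(\cdot,\partial\Omega)\le\diam\Omega$. Hence
\begin{equation}\label{Phi3}
\int_{\{|D\psi|<1\}}(1-|D\psi|)\,w\di x\le M\doteq|\Omega|+\cI\diam\Omega\qquad\forall\,\psi\in\cY_\phi(\Omega).
\end{equation}
Fix $\chi\in C^\infty_c(\Omega)$ with $\chi=1$ on $E$. Given $\phi_0\in\FF$, Theorem \ref{teo_BS} with zero source provides a strictly spacelike $\psi_0\in\cY_{\phi_0}(\Omega)$. Choose $\delta>0$ such that $|D\psi_0|+3\delta|D\chi|\le1-\delta$ on $\supp\chi$, and put $\psi_1=\psi_0+3\delta\chi$. If $\|\phi-\phi_0\|_\infty<\delta$, then for $i=0,1$ the function
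\[
\psi=\max\big\{\psi_i-\delta,\ \min\{u,\psi_i+\delta\}\big\}
\]
belongs to $\cY_\phi(\Omega)$, and $D\psi=D\psi_i$ on the open set $\{|u-\psi_i|>\delta\}$. These two sets cover $E$, so \eqref{Phi3} gives $\int_Ew\di x\le2M/\delta$. Finitely many of the neighborhoods $\{\|\phi-\phi_0\|_\infty<\delta\}$ cover $\FF$, and (i) follows.

(ii) Sobolev's inequality gives $\|u\|_{2^*}\le C\|Du\|_2$, and averaging over unit balls gives $\|u\|_\infty\le1+C\|u\|_{2^*}$. Since $p/(p-1)\ge2^*$, interpolation and $I_\rho(u)\le I_\rho(0)$ yield
\[
\tfrac12\|Du\|_2^2\le\int u\di\rho\le C\,\cI\,(1+\|Du\|_2).
\]
This bounds $\|Du\|_2$, and hence $\|u\|_\infty$ and $\int u\di\rho$. Now take $\psi=0$ in \eqref{Phi1} and \eqref{Phi2}.

Finally, the light segments of length at least $1/n$ lying in a given compact subset of $\Omega$ have compact union, so $L_\rho$ is Borel. At a point of $L_\rho$, either $u$ is not differentiable or $w=+\infty$. Thus $|L_\rho|=0$.
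\end{proof}

\section{Main tools}\label{sec_tools}

\subsection{First variation through Lipschitz envelopes}

\begin{theorem}\label{teo_EL}
In either setting {\rm(B)} or {\rm(E)}, $u_\rho$ weakly solves \eqref{BI} on every open set $\Omega'\subset\Omega$ such that $|\rho|(L_\rho\cap\Omega')=0$.
\end{theorem}

The hypothesis cannot be dropped: in \cite[Corollary 1.10]{BIMM}, solvability is destroyed by placing two charges at the ends of a light segment.

The theorem will follow from a lemma that holds for any $1$-Lipschitz function with integrable energy density. The envelope in it is McShane's \cite{McShane}. Differentiating such an envelope with respect to $t$ is a device from optimal transport (see Gangbo \cite{Gangbo}), and the semiconcavity used in Step 2 is standard for distance functions \cite{CS}. The point here is that they combine to give the exact first variation of the area.

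\begin{lemma}\label{lem_env}
Let $B$ be a ball, and let $u$ be $1$-Lipschitz on $\overline B$ with $w\in L^1(B)$. Let $\eta\in\Lip_c(B)$ satisfy $\eta\ge0$ and $|D\eta|\le1$. For $t\in(0,1)$ define
\[
v_t(x)\doteq\min_{y\in\overline B}\big\{u(y)+t\eta(y)+|x-y|\big\},\qquad x\in\overline B .
\]
Then $v_t$ is $1$-Lipschitz and $u\le v_t\le u+t\eta$. Moreover, as $t\downarrow0$,
\begin{itemize}
\item[{\rm(a)}] $(v_t(x)-u(x))/t\to\eta(x)$ at each $x$ that lies on no light segment of $u$ in $\overline B$;
\item[{\rm(b)}] $\displaystyle\frac1t\int_B\big(a(Du)-a(Dv_t)\big)\di x\to\int_Bw\,Du\cdot D\eta\di x$.
\end{itemize}
\end{lemma}

\begin{proof}
A minimum of $1$-Lipschitz functions is $1$-Lipschitz. The choice $y=x$ gives $v_t\le u+t\eta$, while $v_t\ge u$ because $u$ is $1$-Lipschitz and $\eta\geq0$. Set
\[
g_t\doteq u+t\eta-v_t\in[0,t\eta],\qquad N_t\doteq\{g_t>0\}.
\]
The set $N_t$ is open and $N_t\Subset B$.

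\medskip
\noindent\textbf{Step 1:} \textsl{proof of {\rm(a)}.}
With $d(x,y)\doteq|x-y|-u(x)+u(y)\ge0$, we have
\[
\frac{g_t(x)}{t}=\max_{y\in\overline B}\Big\{\eta(x)-\eta(y)-\frac{d(x,y)}{t}\Big\}.
\]
In particular, the sets $N_t$ shrink as $t\downarrow0$. Call $y$ a \emph{vertex for $x$} if it attains this maximum, or equivalently the minimum defining $v_t(x)$. Since $\eta$ is $1$-Lipschitz, a vertex satisfies
\begin{equation}\label{vertex}
g_t(x)+d(x,y)\le t|x-y| .
\end{equation}
Fix $x$ and choose vertices $y_t$. By \eqref{vertex}, any limit point $y$ of $y_t$ as $t\downarrow0$ has $d(x,y)=0$. If $x$ lies on no light segment, this forces $y=x$. Hence $g_t(x)/t\le|x-y_t|\to0$, which is (a).

\medskip
\noindent\textbf{Step 2:} \textsl{with $c\doteq4m+2$, we have}
\begin{equation}\label{key}
\int_{N_t}w^{-2}\di x\le c\,t\,|N_t| .
\end{equation}
We omit the subscript $t$. Since $g$ is continuous and positive on $N$, each point of $N$ is the center of a ball $U\subset N$ so small that
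\[
\frac{\inf_Ug}{t}-\diam U\ \ge\ r\doteq\frac{\sup_Ug}{2t}.
\]
By \eqref{vertex}, a vertex $y$ for any point of $U$ has distance at least $r$ from $U$. The Hessian of $x\mapsto|x-y|$ is then at most $I/r$ on $U$. Thus $v-|x|^2/(2r)$ is concave on $U$, being a minimum of concave functions. Consequently $\Delta v\le m/r\le2mt/g$ in the sense of distributions on $U$. By a partition of unity,
\[
-\int_NDv\cdot D\zeta\di x\le2mt\int_N\frac{\zeta}{g}\di x\qquad\text{for all }0\le\zeta\in\Lip_c(N).
\]
Taking $\zeta=(g-\eps)_+$ and letting $\eps\downarrow0$, we obtain
\begin{equation}\label{lap}
-\int_NDv\cdot Dg\di x\le2mt\,|N| .
\end{equation}
At $x\in N$, the function $v$ is touched from above by a cone of slope one with vertex $y\ne x$. So $|Dv|=1$ a.e.\ on $N$, and there
\[
-Dv\cdot Dg=1-Dv\cdot Du-t\,Dv\cdot D\eta\ge1-|Du|-t\ge\tfrac12w^{-2}-t .
\]
Inserting this into \eqref{lap} gives \eqref{key}.

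\medskip
\noindent\textbf{Step 3:} \textsl{proof of {\rm(b)}.}
Let $s\doteq(2ct)^{-1/2}$. By \eqref{key} and Chebyshev's inequality, $|N_t\cap\{w\le s\}|\le|N_t|/2$. Since $w\in L^1(B)$, it follows that
\[
|N_t|\le2\,|\{w>s\}|\le\frac2s\int_{\{w>s\}}w\di x=o(\sqrt t).
\]
We have $a(Dv_t)=0$ a.e.\ on $N_t$, so the Cauchy--Schwarz inequality and \eqref{key} give
\[
0\le\int_{N_t}\big(a(Du)-a(Dv_t)\big)\di x=\int_{N_t}w^{-1}\di x\le\sqrt{ct}\;|N_t|=o(t).
\]
Almost everywhere on $B\setminus N_t$ we have $Dv_t=Du+tD\eta$, whence
\[
\frac{a(Du)-a(Dv_t)}{t}=\frac{2Du\cdot D\eta+t|D\eta|^2}{a(Du)+a(Du+tD\eta)} .
\]
The right-hand side is bounded by $3w$ in absolute value. Almost every point lies outside $N_t$ for small $t$, and there the right-hand side tends to $w\,Du\cdot D\eta$. Dominated convergence proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo_EL}]
Let $B\Subset\Omega'$ be a ball and $u=u_\rho$. By Proposition \ref{prop_L1}, $w\in L^1(B)$. Take $\eta$ and $v_t$ as in Lemma \ref{lem_env}. Since $v_t=u$ near $\partial B$, \eqref{min} gives
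\[
\frac1t\int_B\big(a(Du)-a(Dv_t)\big)\di x\ge\int_B\frac{v_t-u}{t}\di\rho .
\]
The last integrand lies between $0$ and $\eta$, and by (a) it tends to $\eta$ at $|\rho|$-almost every point. Letting $t\downarrow0$ and using (b), we get
\[
\int_Bw\,Du\cdot D\eta\di x\ge\int_B\eta\di\rho .
\]
The same argument applies to $-u$, which minimizes $I_{-\rho}$ for the opposite boundary values and has the same light segments. It gives the reverse inequality. By a partition of unity, each element of $\Lip_c(\Omega')$ is a finite linear combination of such functions $\eta$.
\end{proof}

\subsection{Absence of light segments in the plane}

The next lemma is a quantitative form of the planar case of \cite[Theorem 1.11]{DM}.

\begin{lemma}\label{lem_2d}
Let $u$ be $1$-Lipschitz on $\overline{B_r(o)}\subset\R^2$, with $\int_{B_r(o)}w\di x\le\Lambda r^2$. Then
\[
|u-u(o)|\le\big(1-e^{-16\Lambda}\big)\,r\qquad\text{on }\partial B_r(o).
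\]
\end{lemma}

\begin{proof}
After a translation and a scaling, $o=0$, $u(0)=0$ and $r=1$. After a rotation and possibly a change of sign, $\max_{\partial B_1}|u|=u(1,0)=1-\delta^2$ with $\delta\ge0$. For $0<y<\frac12$, the Lipschitz bound and $\sqrt{1/16+y^2}\le\frac14+2y^2$ give
\[
u(\tfrac14,y)\le\tfrac14+2y^2,\qquad u(\tfrac34,y)\ge\tfrac34-\delta^2-2y^2 .
\]
Note that $w^{-2}\le2(1-\partial_1u)$. For a.e.\ such $y$, the mean value of $w^{-2}$ on the segment $[\frac14,\frac34]\times\{y\}\subset B_1$ is therefore at most $4\delta^2+16y^2\le(2\delta+4y)^2$. By Jensen's inequality, the mean value of $w$ there is at least $(2\delta+4y)^{-1}$. Hence
\[
\Lambda\ge\frac12\int_0^{1/2}\frac{\mathrm{d}y}{2\delta+4y}=\frac18\log\Big(1+\frac1\delta\Big),
\]
where the right-hand side is infinite if $\delta=0$. It follows that $\delta\ge e^{-8\Lambda}$.
\end{proof}

\subsection{Local second fundamental form estimate}

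Throughout this subsection $m\ge2$, $\theta\in(0,1)$ and $\sigma\doteq\frac12\sqrt{1-\theta}$, and $C$ denotes constants depending only on $m$ and $\theta$.

Cut-off functions built from the Lorentzian distance go back to the gradient estimates of Cheng and Yau \cite{CY}; see also \cite{BS,Ecker}. In \cite{BIMM} they are used in integral form, together with a refined Kato inequality whose role is played here by \eqref{kato}. We modify the cut-off in two ways. A weight $\lambda>1$ in front of $u^2$ produces a positive multiple of $w^2$, and the exponent $m+1$ lets us absorb the cross term by completing a square.

\begin{proposition}\label{prop_smooth}
Let $u\in C^\infty(B_1)\cap C(\overline{B_1})$ satisfy $|Du|<1$ in $B_1$ and $|u|\le\theta$ on $\partial B_1$. Then
\[
\int_{B_\sigma}\big(\|\SF\|^2+w^2\big)\di x\le C\int_{B_1}(1+H^2)\di x .
\]
\end{proposition}

\begin{proof}
We use the notation of Section \ref{sec_geo}. Let $\lambda\doteq1/\theta>1$ and
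\[
\varphi\doteq\sigma^2+\tfrac12\big(\lambda u^2-|x|^2\big),\qquad h\doteq\lambda uw-x\cdot V .
\]
Then $\varphi\ge\sigma^2/2$ on $B_\sigma$ and $\varphi\le-\sigma^2$ on $\partial B_1$. Since $|u|\le2$, we also have $|\varphi|+|D\varphi|\le C$ and $|h|\le Cw$. From $D\varphi=\lambda uDu-x$ and \eqref{basic},
\[
G\,D\varphi=hV-x,\qquad Dh=(\lambda-1)V+S^TD\varphi ,
\]
and therefore
\begin{equation}\label{cutoff}
\diver(G\,D\varphi)=(\lambda-1)|V|^2+D\varphi\cdot SV+hH-m .
\end{equation}
Consider the vector field
\[
Y\doteq\varphi_+^{m+1}\,(SV-HV)+(m+1)\,\varphi_+^{m}\,G\,D\varphi ,
\]
which is of class $C^1$ and compactly supported in $B_1$. Put $\xi\doteq G^{1/2}D\varphi$. On $\{\varphi>0\}$, identities \eqref{jacobi} and \eqref{cutoff} give
\begin{align*}
\diver Y={}&\varphi^{m+1}\big(|A|^2-H^2\big)+m(m+1)\varphi^{m-1}|\xi|^2\\
&+(m+1)\varphi^m\Big[2D\varphi\cdot SV+(\lambda-1)|V|^2+H(h-V\cdot D\varphi)-m\Big].
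\end{align*}
By \eqref{basic} and \eqref{defA},
\[
D\varphi\cdot SV=\xi\cdot A\,Du=\xi\cdot\mathring A\,Du+\frac Hm\,V\cdot D\varphi .
\]
Using also $|V|^2=w^2-1$, we can write
\[
\diver Y=\varphi^{m-1}Q+(m+1)(\lambda-1)\varphi^mw^2+\varphi^mR,
\]
where
\begin{align*}
Q&=\varphi^2|\mathring A|^2+2(m+1)\varphi\,\xi\cdot\mathring A\,Du+m(m+1)|\xi|^2,\\
R&=-\tfrac{m-1}{m}\,\varphi H^2+(m+1)\Big[H\big(h-\tfrac{m-2}{m}V\cdot D\varphi\big)-m-\lambda+1\Big].
\end{align*}
Completing the square in $\xi$ and applying \eqref{kato}, we find
\[
Q\ge\varphi^2\Big(|\mathring A|^2-\frac{m+1}{m}|\mathring A\,Du|^2\Big)\ge\frac{\varphi^2}{m^2}|\mathring A|^2 .
\]
Young's inequality gives
\[
|R|\le C(1+H^2+|H|w)\le m(\lambda-1)w^2+C(1+H^2).
\]
Since $\int_{B_1}\diver Y\di x=0$, we conclude that
\[
\int_{B_1}\Big(\frac{\varphi_+^{m+1}}{m^2}|\mathring A|^2+(\lambda-1)\varphi_+^mw^2\Big)\di x\le C\int_{B_1}(1+H^2)\di x .
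\]
The claim follows, because $\varphi\ge\sigma^2/2$ on $B_\sigma$ and $\|\SF\|^2=|\mathring A|^2+H^2/m$.
\end{proof}

To pass to minimizers, it is enough to approximate on a single ball.

\begin{theorem}\label{teo_est}
In either setting {\rm(B)} or {\rm(E)}, suppose that
\begin{equation}\label{osc}
B_r(o)\Subset\Omega,\qquad\osc_{\partial B_r(o)}u_\rho\le2\theta r,
\end{equation}
and that $\rho\in L^2(B_r(o))$. Then
\[
\int_{B_{\sigma r}(o)}\big(r^2\|\SF_\rho\|^2+w_\rho^2\big)\di x\le C\int_{B_r(o)}(1+r^2\rho^2)\di x .
\]
\end{theorem}

\begin{proof}
By translating, scaling and adding a constant to $u=u_\rho$, we may assume that the ball is $B_1$ and that $|u|\le\theta$ on $\partial B_1$. In this proof all actions are computed on $B_1$.

Choose $\rho_j\in C^\infty_c(B_1)$ converging to $\rho$ in $L^2(B_1)$. The functions $\psi_j=(1-1/j)u$ are spacelike. Let $u_j$ minimize $I_{\rho_j}$ with the boundary values of $\psi_j$. By Theorem \ref{teo_BS} and Remark \ref{rem_reg}, $u_j$ satisfies the assumptions of Proposition \ref{prop_smooth} with $H=-\rho_j$. Hence
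\begin{equation}\label{estj}
\int_{B_\sigma}\big(|A_j|^2+w_j^2\big)\di x\le C\int_{B_1}(1+\rho_j^2)\di x ,
\end{equation}
where $A_j$ and $w_j$ are associated with $u_j$.

Along a subsequence, $u_j$ converges uniformly, and weakly in $W^{1,2}$, to a $1$-Lipschitz function $v$ with $v=u$ on $\partial B_1$. By convexity and minimality,
\[
I_\rho(v)\le\liminf_jI_{\rho_j}(u_j)\le\lim_jI_{\rho_j}(\psi_j)=I_\rho(u),
\]
so $v=u$. Since $|D^2u_j|\le|A_j|$, the sequence is bounded in $W^{2,2}(B_\sigma)$. Thus $u\in W^{2,2}(B_\sigma)$ and, along a further subsequence, $D^2u_j\rightharpoonup D^2u$ in $L^2(B_\sigma)$ and $Du_j\to Du$ a.e.\ on $B_\sigma$.

Recall that $|Du|<1$ a.e. By Egorov's theorem, $B_\sigma$ is, up to a null set, an increasing union of sets $E$ on which $Du_j\to Du$ uniformly and $\sup_E|Du|<1$. On each of them $w_j\to w$ uniformly and, by \eqref{defA}, $A_j\rightharpoonup A$ in $L^2(E)$. By lower semicontinuity, \eqref{estj} gives the required bound with $E$ in place of $B_\sigma$. Monotone convergence completes the proof.
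\end{proof}

\begin{corollary}\label{cor_cover}
Let $\Omega''\subset\Omega'\subset\Omega$ be bounded open sets, $\rho\in L^2(\Omega')$ and $r>0$. If every $o\in\Omega''$ satisfies \eqref{osc} and $B_r(o)\subset\Omega'$, then
\[
\int_{\Omega''}\big(r^2\|\SF_\rho\|^2+w_\rho^2\big)\di x\le C\int_{\Omega'}(1+r^2\rho^2)\di x .
\]
\end{corollary}

\begin{proof}
Take a maximal family of points $o_i\in\Omega''$ with mutual distances at least $\sigma r$. The balls $B_{\sigma r}(o_i)$ cover $\Omega''$, and no point lies in more than $(1+2/\sigma)^m$ of the balls $B_r(o_i)$. Now sum the estimates of Theorem \ref{teo_est}.
\end{proof}

\section{Proofs of the main theorems}\label{sec_proofs}

\subsection{Proof of Theorem \ref{teo_2d}}

(i) By Proposition \ref{prop_L1}, $w_\rho$ is integrable on every disc $B_r(o)\Subset\Omega$. By Lemma \ref{lem_2d}, no radius of such a disc is a light segment. Hence $L_\rho=\emptyset$, and Theorem \ref{teo_EL} applies with $\Omega'=\Omega$.

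(ii) Let $r=\eps/2$ and $E=\{x\in\Omega:\dist(x,\partial\Omega)\ge r\}$. For each $o\in\Omega'_\eps$ we have $\overline{B_r(o)}\subset\Omega'\cap E$. Proposition \ref{prop_L1}(i) gives $\int_Ew_\rho\di x\le\Lambda r^2$ for some $\Lambda=\Lambda(\Omega,\FF,\cI,\eps)>0$. By Lemma \ref{lem_2d}, condition \eqref{osc} holds with $\theta=1-e^{-16\Lambda}$. Apply Corollary \ref{cor_cover} with $\Omega''=\Omega'_\eps$.

(iii) Let $B\Subset\Omega'$ be a ball. Since $u_\rho$ is spacelike on $B$, its boundary values belong to $\Spa(\partial B)$. It is the minimizer on $B$ for these values, and $\rho\in L^\infty(B)$. The claim follows from Theorem \ref{teo_BS} and Remark \ref{rem_reg} applied on $B$. \qed

\subsection{Proof of Theorem \ref{teo_md}}

(i) Let $\Omega'=\Omega\setminus(\Sigma\cap K_\rho)$. Then $L_\rho\cap\Omega'$ is a Lebesgue null subset of $\Omega\setminus\Sigma$, where $\rho$ is absolutely continuous. So Theorem \ref{teo_EL} applies.

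(ii) Each $o\in\overline{\Omega'}$ is the center of a ball $B_r(o)\Subset\Omega\setminus(\Sigma\cup K_\rho)$. The oscillation of $u_\rho$ on $\partial B_r(o)$ is attained at a pair of points, and it can equal $2r$ only if they are the ends of a light segment. Hence \eqref{osc} holds for some $\theta\in(0,1)$, and Theorem \ref{teo_est} gives integrability near $o$. The claim follows by compactness of $\overline{\Omega'}$.

(iii) The minimizer is spacelike on every ball $B\Subset\Omega\setminus K_\rho$, so the proof of Theorem \ref{teo_2d}(iii) applies. \qed

\subsection{Proof of Theorem \ref{teo_entire}}

The measure $\rho$ is absolutely continuous and $|L_\rho|=0$, so $u_\rho$ solves \eqref{BI} by Theorem \ref{teo_EL}. By Proposition \ref{prop_L1}(ii), $\|u_\rho\|_\infty\le\cJ(m,p,\cI)$. Therefore \eqref{osc} holds at every $o\in\R^m$ with $\theta=\frac12$ and $r=\cI_0\doteq2\cJ$. If $\dist(\Omega'',\partial\Omega')\ge\cI_0$, then $B_r(o)\subset\Omega'$ for each $o\in\Omega''$, and Corollary \ref{cor_cover} gives the estimate. \qed

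\end{document}
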